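\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\et}{\textup{\'et}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Isom}{Isom}

\swapnumbers
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\numberwithin{equation}{section}

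\begin{document}

\title[Purity after blowing up]{Purity for torsors after blowing up, and signatures of unramified forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a smooth variety over a field and let $G$ be a reductive group. A $G$-torsor defined outside a closed subset of codimension two need not extend to $X$. We prove that it always extends to a blow-up of $X$ centered in that subset. Thus the purity question of Colliot-Th\'el\`ene and Sansuc has a positive answer up to blowing up, for every reductive group and in every dimension and characteristic. The proof rests on a valuative criterion for extending maps to quotients of affine schemes by $\GL_n$. It follows that the unramified Witt ring of $X$ is the direct limit of the Witt rings of its blow-ups. We apply this to Knebusch's problem on the signatures of unramified quadratic forms over a real variety. On a complete intersection of dimension $d$, the signatures on any two real components are congruent modulo the least power of $2$ that is at least $2d$. Intersections of two quadrics show that this modulus is optimal for every $d\geq 2$.
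\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth variety over a field $k$, with function field $K$, and let $G$ be a reductive group over $X$. Varieties are taken to be integral and separated. A $G$-torsor over $K$ is \emph{unramified on $X$} if it extends over the local ring of every point of codimension one.

In \cite[\S 6]{CTS}, Jean-Louis Colliot-Th\'el\`ene and Jean-Jacques Sansuc asked whether an unramified torsor always comes from a torsor over $X$, and they proved this when $\dim X\leq 2$. In higher dimension the answer is negative: Benjamin Antieau and Ben Williams gave counterexamples for $\mathrm{PGL}_p$, for every prime $p$ \cite{AW}. There remains the birational form of the question, in which one may replace $X$ by a blow-up.

For $G=\GL_n$ one extends a vector bundle to a coherent sheaf and applies the flattening theorem of Raynaud and Gruson \cite{RG}. The same argument with twisted sheaves treats $\mathrm{PGL}_n$. For other groups, such as orthogonal or exceptional groups, flattening an associated vector bundle is not enough, because the $G$-structure degenerates along the exceptional divisors. We answer the birational question for all reductive groups. The next statement is Corollary \ref{cor:torsors} in Section \ref{subsec:purity}.

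\begin{theorem}\label{thm:intro1}
Let $G$ be a reductive group scheme over $X$, or a smooth affine $k$-group with reductive identity component.
\begin{enumerate}[(i)]
\item If $Z\subset X$ is closed of codimension at least $2$, then every $G$-torsor over $X\setminus Z$ extends to the blow-up of $X$ along some closed subscheme supported in $Z$.
\item Every $G$-torsor over $K$ that is unramified on $X$ extends to a blow-up of $X$.
\end{enumerate}
If $k$ has characteristic $0$, the blow-up can be chosen smooth.
\end{theorem}

We deduce this from a criterion in which neither smoothness nor a base field plays a role. It is proved as Theorem \ref{thm:criterion}.

\begin{theorem}\label{thm:intro2}
Let $S$ be an integral noetherian scheme, $U\subset S$ a nonempty open subset, and $Y$ an affine $S$-scheme of finite type with an action of $\GL_n$. A section of the stack $[Y/\GL_n]$ over $U$ extends to a blow-up of $S$ centered outside $U$ if and only if the following holds. For every valuation ring $R$ and every morphism $\Spec R\to S$ sending the generic point into $U$, the induced point of $[Y/\GL_n]$ over the fraction field of $R$ extends to $R$.
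\end{theorem}

Extensions over valuation rings are far from unique, so the difficulty is to glue them. We compare two local extensions through their elementary divisors, and pass from one to the other by truncating these divisors along a fan determined by the weights of $Y$.

For orthogonal groups the result concerns the unramified Witt ring $W_\nr(X)$. The map $W(X)\to W_\nr(X)$ is bijective when $\dim X\leq 3$ and surjective when $\dim X=4$, by work of Paul Balmer and Charles Walter \cite{BW}. In arbitrary dimension we obtain the following (see Corollary \ref{cor:witt}).

\begin{corollary}
If $\operatorname{char}k\neq 2$, then $\varinjlim W(X')\to W_\nr(X)$ is an isomorphism, where $X'$ runs through the blow-ups of $X$.
\end{corollary}

Now let $k=\R$ and $d=\dim X$. The signature defines a ring homomorphism
\[
\sign:W_\nr(X)\to H^0(X(\R),\Z).
\]
Manfred Knebusch raised the problem of finding its image, and solved it for curves \cite{Kn}. The cokernel $C_X$ is killed by $2^d$, by a theorem of Samuel Lerbet; see \cite[\S 1.3]{BL} for this and for the earlier bounds. Lower bounds are hard to obtain when $X$ is projective. Olivier Benoist and Lerbet recently showed that the exponent $2^d$ is attained by projective varieties for $d\leq 4$ \cite[Theorems 1.6 and 1.7]{BL}. Their method controls unramified cohomology in degrees at most $3$, and they point out the lack of an efficient criterion in higher degrees. Special quadric fibrations can be approached through the results of Bruno Kahn and R.~Sujatha on Pfister quadrics \cite{KS}.

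Theorem \ref{thm:intro1} yields a topological constraint on the signature modulo every power of $2$, on every smooth real variety (Proposition \ref{prop:sw}). For complete intersections it takes the following form, proved in Section \ref{sec:signatures}.

\begin{theorem}\label{thm:intro3}
Let $X$ be a smooth complete intersection of dimension $d\geq 2$ in a real projective space, and let $2^e$ be the least power of $2$ with $2^e\geq 2d$. Then the signature of any element of $W_\nr(X)$ is constant modulo $2^e$ on $X(\R)$. For the intersections of two quadrics \eqref{eqn:twoquadrics}, whose real locus has two components, $C_X\simeq\Z/2^e$.
\end{theorem}

These lower bounds are linear in $d$. They do not answer \cite[Question 1.8]{BL}, which asks for projective examples of exponent $2^d$.

\section{Lattices on blow-ups}\label{sec:lattices}
Here we restate the extension problem in terms of lattices and collect the standard facts on blow-ups that are used later. Until the end of Section \ref{subsec:criterion}, $X$ is any integral noetherian scheme, $K$ is its function field, and $U\subset X$ is a nonempty open subset.

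\subsection{Bundles with structure}
Fix an affine morphism of finite type $Y\to X$ and a left action of $\GL_n$ on $Y$ over $X$. For an $X$-scheme $S$, we write $Y(S)$ for the set of $X$-morphisms $S\to Y$.

\begin{definition}
A $Y$-bundle over an $X$-scheme $S$ is a pair $(\E,\tau)$, where $\E$ is a vector bundle of rank $n$ over $S$ and $\tau$ is an equivariant $X$-morphism from the frame bundle of $\E$ to $Y$.
\end{definition}

So $\tau$ attaches to each local basis $\e=(e_1,\dots,e_n)$ of $\E$ a point $\tau(\e)$ of $Y$, and $\tau(\e g)=g^{-1}\tau(\e)$ for $g\in\GL_n$. The $Y$-bundles over $S$ are the $S$-points of $[Y/\GL_n]$.

\begin{lemma}\label{lem:torsors}
Suppose that $X$ is a smooth variety and that $G$ is as in Theorem \ref{thm:intro1}. Then there are $n$ and $Y$ such that $G$-torsors and $Y$-bundles over $X$-schemes are equivalent, compatibly with base change.
\end{lemma}
\begin{proof}
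There is a closed embedding $G\subset\GL(\V)$ for a vector bundle $\V$ of some rank $n$. For group schemes over $X$ this is \cite[Corollary 3.2]{Tho}. Put $Y=\Isom(\V,\OO_X^n)/G$. It is affine and of finite type over $X$; see \cite{Ric} over a field and \cite[Theorem 9.4.1]{Alp} in general. Since $\Isom(\V,\OO_X^n)$ is a $\GL_n$-torsor over $X$, we have $[Y/\GL_n]\simeq BG$.
\end{proof}

\subsection{Models}\label{subsec:models}
A blow-up is \emph{admissible} if its center is disjoint from $U$. A \emph{model} is an admissible blow-up $X'$ of $X$, and we regard $U$ as an open subset of $X'$. We use the following facts \cite[I, \S 5.1]{RG}.
\begin{enumerate}[(a)]
\item An admissible blow-up of a model is a model, and any two models are dominated by a third.
\item An admissible blow-up of an open subset of a model extends to an admissible blow-up of that model.
\end{enumerate}
After a first blow-up, the complement of $U$ is the support of an effective Cartier divisor $H$. If $J\subset K$ is a coherent fractional ideal with $J|_U=\OO_U$, then $J\cdot\OO(-mH)$ is an ideal for large $m$. Blowing it up gives:
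\begin{enumerate}[(c)]
\item[(c)] A coherent fractional ideal that is trivial on $U$ generates an invertible fractional ideal on some admissible blow-up.
\end{enumerate}
When we pass to a higher model, we keep the same names for the pullbacks of open sets, divisors and vector bundles.

\subsection{Integral lattices}
Fix a $Y$-bundle $(\E,\tau)$ over $U$, with generic fiber $\E_K$.

\begin{definition}
Let $\Omega$ be a nonempty open subset of a model. A lattice on $\Omega$ is a locally free $\OO_\Omega$-submodule $\LL$ of rank $n$ of the constant sheaf $\E_K$ that coincides with $\E$ on $\Omega\cap U$. It is integral if, for every local basis $\e$ of $\LL$, the point $\tau(\e)\in Y(K)$ extends over the open set on which $\e$ is a basis.
\end{definition}

Such extensions are unique, since $Y$ is separated over $X$. By equivariance, integrality may be checked on one basis near each point. The pullback of an integral lattice to a higher model is an integral lattice. The $Y$-bundle $(\E,\tau)$ extends to a model if and only if that model carries an integral lattice.

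\begin{lemma}\label{lem:flatten}
Let $\LL$ be a lattice on an open subset $\Omega\supset U$ of a model $X'$. After a blow-up centered outside $\Omega$, it extends to a lattice on $X'$, not necessarily integral.
\end{lemma}
\begin{proof}
Extend $\LL$ to a coherent subsheaf of $\E_K$ on $X'$. By \cite[I, 5.2.2]{RG}, its pullback to a suitable blow-up centered outside $\Omega$ is locally free modulo torsion.
\end{proof}

\section{Gluing integral lattices}\label{sec:gluing}

\subsection{Elementary divisors}
For Cartier divisors we write $A\leq B$ when $B-A$ is effective.

\begin{lemma}\label{lem:smith}
Let $\M$ and $\LL$ be lattices on a model. After passing to a higher model, there are Cartier divisors $\Delta_1\leq\dots\leq\Delta_n$, trivial on $U$, with the following property. Near each point $\M$ has a basis $\e$ such that $(\lambda_1e_1,\dots,\lambda_ne_n)$ is a basis of $\LL$, where $\lambda_i\in K^\times$ is a local equation of $\Delta_i$.
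\end{lemma}
\begin{proof}
Locally, express a basis of $\LL$ in a basis of $\M$. The $r\times r$ minors of this matrix generate a fractional ideal $J_r$ that does not depend on the bases and is trivial on $U$. By (c) we may assume that all $J_r$ are invertible.

Over a local ring, $J_1$ is then generated by one entry of the matrix. Move this entry to the corner and use it to clear its row and column. The remaining block has determinantal ideals $J_{r+1}J_1^{-1}$, which are again invertible, and its entries are multiples of the corner entry. By induction the matrix becomes diagonal, with $\lambda_{i+1}/\lambda_i$ regular. Finally, $\lambda_i$ generates $J_iJ_{i-1}^{-1}$, where $J_0=\OO$, so its divisor is globally defined.
\end{proof}

We call such a basis $\e$ \emph{adapted}. We put $\Delta=(\Delta_1,\dots,\Delta_n)$. An integral linear form $\psi=(\psi_1,\dots,\psi_n)$ gives the divisor $\psi(\Delta)=\sum\psi_i\Delta_i$, with local equation $\lambda^\psi=\prod\lambda_i^{\psi_i}$.

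\subsection{A fan adapted to $Y$}\label{subsec:fan}
Say that a function $f$ on $Y$ has weight $\chi\in\Z^n$ if $f(t^{-1}y)=t^\chi f(y)$ for all diagonal matrices $t$. Cover $X$ by finitely many affine open sets. Over each of them, choose finitely many functions that generate the coordinate algebra of $Y$ and that each have a weight. We call them the \emph{chosen generators}, and we let $\Xi$ be the finite set of their weights.

Consider the cone
\[
C=\{t\in\R^n: t_1\leq\dots\leq t_n\}.
\]
Subdivide it by the coordinate hyperplanes and by the hyperplanes $\chi=0$ for nonzero $\chi\in\Xi$. Then refine the result to a nonsingular fan $\Sigma$ \cite[\S 2.6]{Ful}. Let $\mu_\rho\in\Z^n$ be the primitive generator of a ray $\rho$ of $\Sigma$. The fan has these properties:
\begin{enumerate}[(i)]
\item its support is $C$;
\item the vectors $\mu_\rho$ in a maximal cone form a basis of $\Z^n$;
\item on each cone, each $\chi\in\Xi$ is everywhere $\geq0$ or everywhere $\leq 0$.
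\end{enumerate}

\begin{lemma}\label{lem:coordinates}
Let $\Delta$ be as in Lemma \ref{lem:smith}. After passing to a higher model, there are effective Cartier divisors $A_\rho$, disjoint from $U$, such that
\[
\Delta=\sum_\rho A_\rho\,\mu_\rho
\]
and such that, for every point $x$, the rays $\rho$ with $x\in A_\rho$ lie in one cone of $\Sigma$.
\end{lemma}
\begin{proof}
For a maximal cone $\sigma$, let $(\psi_{\sigma,\rho})_{\rho\subset\sigma}$ be the basis dual to $(\mu_\rho)_{\rho\subset\sigma}$. Let $\Psi$ be the set of all these forms. By (c) we may assume that the fractional ideals $(1,\lambda^\psi)$ are invertible for $\psi\in\Psi$. At each point $x$, one of $\lambda^\psi$ and $\lambda^{-\psi}$ then lies in $\OO_x$.

Choose a valuation $v$ of $K$ whose ring dominates $\OO_x$. If $v(\lambda^\psi)\geq0$ and $\lambda^{-\psi}\in\OO_x$, then $\lambda^{-\psi}$ has value $0$ and is a unit of $\OO_x$. Hence, for $\psi\in\Psi$, the inequality $v(\lambda^\psi)\geq 0$ implies $\lambda^\psi\in\OO_x$.

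A finitely generated ordered abelian group embeds in some $\R^m$ with the lexicographic order. Composing with $(r_j)\mapsto\sum\epsilon^jr_j$ for small $\epsilon>0$, we find $t\in\R^n$ on which the forms in $\Psi$ and the forms $t_{i+1}-t_i$ have the same signs as on $(v(\lambda_i))_i$. Then $t\in C$, so $t$ lies in a maximal cone $\sigma$. It follows that all $\psi_{\sigma,\rho}(\Delta)$ are effective near $x$. There we set $A_\rho=\psi_{\sigma,\rho}(\Delta)$ for $\rho\subset\sigma$ and $A_\rho=0$ otherwise.

It remains to see that these local definitions agree. Let $(\tilde A_\rho)$ be a second one, coming from a cone $\tilde\sigma$. There is an integral linear form $\ell$ that is $\geq0$ on $\sigma$, is $\leq0$ on $\tilde\sigma$, and vanishes on each of them exactly along $\sigma\cap\tilde\sigma$ \cite[\S 1.2]{Ful}. The divisor
\[
\ell(\Delta)=\sum\ell(\mu_\rho)A_\rho=\sum\ell(\mu_\rho)\tilde A_\rho
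\]
is both $\geq 0$ and $\leq 0$. So $A_\rho=\tilde A_\rho=0$ unless $\rho\subset\sigma\cap\tilde\sigma$. For the remaining rays, applying $\psi_{\sigma,\rho}$ to $\Delta$ gives $A_\rho=\tilde A_\rho$.
\end{proof}

\subsection{Intermediate lattices}
Lowering the divisors $A_\rho$ moves $\LL$ toward $\M$.

\begin{lemma}\label{lem:intermediate}
In the situation of Lemmas \ref{lem:smith} and \ref{lem:coordinates}, let $A'_\rho$ be Cartier divisors with $0\leq A'_\rho\leq A_\rho$. Put $\Delta'=\sum A'_\rho\mu_\rho$, and let $\lambda'_i$ be local equations of its components. There is a lattice $\LL'$ that has $(\lambda'_1e_1,\dots,\lambda'_ne_n)$ as a local basis for every adapted basis $\e$.
\end{lemma}
\begin{proof}
Let $\tilde e_j=\sum_ih_{ij}e_i$ be a second adapted basis. Both $h_{ij}$ and $h_{ij}\lambda_j/\lambda_i$ are regular. By symmetry it is enough to show that $h_{ij}\lambda'_j/\lambda'_i$ is regular. Recall that each $\mu_\rho$ lies in $C$. For $i\leq j$ the claim follows from
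\[
\Delta'_j-\Delta'_i=\sum_\rho(\mu_{\rho,j}-\mu_{\rho,i})A'_\rho\geq0.
\]
For $i>j$ it follows from
\[
(\Delta'_j-\Delta'_i)-(\Delta_j-\Delta_i)=\sum_\rho(\mu_{\rho,i}-\mu_{\rho,j})(A_\rho-A'_\rho)\geq0.
\]
On $U$ we have $\Delta'=0$, so $\LL'=\M=\E$ there.
\end{proof}

\subsection{Gluing by truncation}

\begin{proposition}\label{prop:glue}
Let $\LL_1$ and $\LL_2$ be integral lattices on open subsets $\Omega_1$ and $\Omega_2$ of a model. After passing to a higher model, there is an integral lattice on $\Omega_1\cup\Omega_2$ that equals $\LL_1$ on $\Omega_1$.
\end{proposition}
\begin{proof}
Since $\E$ is integral on $U$, we may assume that both open sets contain $U$. It is enough to find, after an admissible blow-up of $\Omega_2$, an integral lattice on $\Omega_2$ that equals $\LL_1$ on $\Omega=\Omega_1\cap\Omega_2$. Indeed, the blow-up extends by (b), and the two lattices then glue. We therefore work on $\Omega_2$ and put $\M=\LL_2$.

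By Lemma \ref{lem:flatten} we may extend $\LL_1|_\Omega$ to a lattice $\LL$ on $\Omega_2$. After further admissible blow-ups, $\Omega_2\setminus\Omega$ is the support of an effective Cartier divisor $D$, and Lemmas \ref{lem:smith} and \ref{lem:coordinates} apply to $\M$ and $\LL$.

Cover $\Omega_2$ by finitely many affine open sets, each lying over one of the affine open sets of Section \ref{subsec:fan} and carrying an adapted basis $\e$, equations $\lambda_i$ of the $\Delta_i$, and an equation $\delta$ of $D$. On such a set let $f$ be a chosen generator, of weight $\chi$, and put $a=f(\tau(\e))$. The function $a$ is regular because $\M$ is integral. The function
\[
\lambda^\chi a=f\big(\tau(\lambda_1e_1,\dots,\lambda_ne_n)\big)
\]
is regular outside $D$ because $\LL$ is integral on $\Omega$. There are finitely many open sets and generators, so there is one integer $N\geq1$ such that
\begin{equation}\label{eqn:poles}
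a\ \text{ and }\ \delta^N\lambda^\chi a\ \text{ are regular in all cases.}
\end{equation}

Blow up the ideals $\OO(-A_\rho)+\OO(-ND)$. These blow-ups are admissible, and the ideals become $\OO(-B_\rho)$ for effective Cartier divisors $B_\rho\leq A_\rho$. Put $A'_\rho=A_\rho-B_\rho$. Near any point, either $A'_\rho=0$ or $B_\rho=ND$. Let $\LL'$ be the lattice given by Lemma \ref{lem:intermediate}. On $\Omega$ all $B_\rho$ vanish, so $\LL'=\LL_1$ there.

We check that $\LL'$ is integral at a point $x$. This means that each function $(\lambda')^\chi a$ is regular at $x$. Choose a cone $\sigma$ containing all rays $\rho$ with $x\in A_\rho$. For the other rays, $A'_\rho=B_\rho=0$ near $x$.

Suppose first that $\chi(\mu_\rho)\geq0$ for every $\rho$ with $x\in A'_\rho$. Then $\chi(\Delta')\geq0$ near $x$, and $(\lambda')^\chi a$ is regular because $a$ is.

Otherwise there is a ray $\rho_0\subset\sigma$ with $x\in A'_{\rho_0}$ and $\chi(\mu_{\rho_0})\leq-1$. Then $B_{\rho_0}=ND$ near $x$. By property (iii) of the fan, $\chi\leq 0$ on all of $\sigma$. Hence near $x$
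\[
\chi(\Delta')-\chi(\Delta)=\sum_{\rho\subset\sigma}-\chi(\mu_\rho)\,B_\rho\ \geq\ ND.
\]
So $(\lambda')^\chi a$ is a multiple of $\delta^N\lambda^\chi a$ by a regular function, and it is regular by \eqref{eqn:poles}.
\end{proof}

\section{Extension to blow-ups}

\subsection{The valuative criterion}\label{subsec:criterion}
The description of the local rings in the following proof is known from the theory of relative Riemann--Zariski spaces \cite{Tem}. We include the argument since it is short.

\begin{theorem}\label{thm:criterion}
Let $X$ be an integral noetherian scheme, $U\subset X$ a nonempty open subset, and $(\E,\tau)$ a $Y$-bundle over $U$. The following conditions are equivalent:
\begin{enumerate}[(i)]
\item $(\E,\tau)$ extends to an admissible blow-up of $X$;
\item for every valuation ring $R$ with fraction field $F$, and every morphism $\Spec R\to X$ sending $\Spec F$ into $U$, the pullback of $(\E,\tau)$ to $F$ extends to a $Y$-bundle over $R$.
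\end{enumerate}
\end{theorem}
\begin{proof}
That (i) implies (ii) follows from the valuative criterion of properness. Assume (ii). We may suppose that $X\setminus U$ is the support of an effective Cartier divisor.

Let $\mathfrak X$ be the inverse limit of the underlying spaces of all models. It is a cofiltered limit of noetherian spectral spaces along surjections, so it is quasi-compact and maps onto every model. Fix a point $(x')_{X'}$ of $\mathfrak X$. We claim that, for some model $X'$, a neighborhood of $x'$ carries an integral lattice.

Let $A=\varinjlim\OO_{X',x'}\subset K$, and let $\pi\in A$ be a local equation of the boundary divisor. If $\pi$ is a unit, then $x'\in U$ and we take $\E$. Assume that it is not. By (b), every finitely generated ideal of the local domain $A$ that contains a power of $\pi$ is principal.

Put $\p=\bigcap_m\pi^mA$. This is a proper ideal of $A[1/\pi]$. If $a\in A$ is not in $\pi^mA$, then the principal ideal $(a,\pi^m)$ is generated by $a$, so $a$ divides $\pi^m$. Therefore $A[1/\pi]$ is local with maximal ideal $\p$. Let $F$ be its residue field. Any two elements of $A\setminus\p$ generate a principal ideal, so $R=A/\p$ is a valuation ring of $F$. Moreover $A$ is the inverse image of $R$ in $A[1/\pi]$.

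By (ii), the space $\E_F$ has a basis $\bar\e$ with $\tau(\bar\e)\in Y(R)$. Lift it to a basis $\e$ of $\E\otimes A[1/\pi]$. The coordinates of $\tau(\e)$ lie in $A[1/\pi]$ and have residues in $R$. Hence they lie in $A$. As $\E$ is finitely presented and $Y$ is of finite type, there are a model $X'$ and an affine neighborhood $\Omega$ of $x'$ such that $\e$ is a basis of $\E$ over $\Omega\cap U$ and $\tau(\e)\in Y(\Omega)$. Then $\e$ spans an integral lattice on $\Omega$, which proves the claim.

By quasi-compactness and (a), some model is covered by finitely many open sets carrying integral lattices. Repeated use of Proposition \ref{prop:glue} gives an integral lattice on the whole of a higher model.
\end{proof}

\subsection{Curves over valuation rings}
From now on $X$ is a smooth variety of dimension $d$ over a field $k$. We verify condition (ii) by passing a relative curve through the given $R$-point. The second half of the proof is a form of purity on curves over valuation rings; compare the results of Ning Guo and Fei Liu \cite{GL}.

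\begin{proposition}\label{prop:curve}
If $X\setminus U$ has codimension at least $2$, then every $Y$-bundle over $U$ satisfies condition (ii) of Theorem \ref{thm:criterion}.
\end{proposition}
\begin{proof}
Let $x:\Spec R\to X$ be as in (ii). We may assume that the maximal ideal $\m$ of $R$ is nonzero, hence infinite. Shrinking $X$ around the image of the closed point, we may also assume that $X$ is affine and has an \'etale map $q:X\to\A^d_k$. Let $Z$ be the closure of $q(X\setminus U)$, so that $\dim Z\leq d-2$. Let $g$ be a nonzero polynomial vanishing on $Z$, and put $y=q(x)\in R^d$.

Choose $m>\deg g$, and for $c\in\m^d$ define $\gamma:\A^1_R\to\A^d_k$ by
\[
\gamma(s)=y+\gamma_0(s)+cs,\qquad \gamma_0(s)=(s,s^m,\dots,s^{m^{d-1}}).
\]
Substituting $\gamma_0$ sends distinct monomials of degree less than $m$ to distinct powers of $s$. So $f=g(\gamma(s))\in R[s]$ is nonzero modulo $\m$. The image of the map
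\[
Z_F\times(\A^1_F\setminus 0)\to\A^d_F,\qquad(z,s)\mapsto(z-y-\gamma_0(s))/s
\]
has dimension at most $d-1$, while $\m^d$ is Zariski dense in $\A^d_F$. We choose $c$ outside the closure of this image. Then $\gamma^{-1}(Z)\cap\A^1_F$ is contained in $\{s=0\}$.

The affine scheme $\mathcal C=X\times_{\A^d}\A^1_R$ is \'etale over $\A^1_R$, and $x$ defines an $R$-point of it over $s=0$. Let $B$ be the local ring of $\mathcal C$ at the closed point of this section. It is a normal domain, flat over $R[s]$, and $B/sB=R$. Let $W\subset\Spec B$ be the inverse image of $U$.

The set $W$ contains $\{f\neq0\}$. It also contains $\Spec(B\otimes_RF)$, by the choice of $c$ and because $x$ sends $\Spec F$ into $U$. So it contains $\{a\neq0\}$ for some nonzero $a\in R$. Since $f$ has a unit coefficient, it is a nonzerodivisor in $(R/a^j)[s]$ for all $j$, and by flatness also in $B/a^jB$. Hence $B[1/a]\cap B[1/f]=B$, and
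\begin{equation}\label{eqn:hartogs}
\Gamma(W,\OO)=B.
\end{equation}

Next we show that the pullback $\E_W$ is free. Extend $\E^\vee$ to a coherent sheaf on $X$, choose a finite free presentation, pull it back to $\mathcal C$ and dualize. This gives a map $\OO(\mathcal C)^r\to\OO(\mathcal C)^{r'}$. Its image is torsion free over $R$, hence flat over $R$, hence finitely presented over $\OO(\mathcal C)$ \cite[I, 3.4.6]{RG}. So $M=\ker(B^r\to B^{r'})$ is a finitely generated $B$-module, and it restricts to $\E_W$ on $W$.

The quotient $B^r/M$ has no $s$-torsion, so $M/sM$ embeds in $R^r$. Being finitely generated and torsion free over a valuation ring, $M/sM$ is free. Its rank is $n$, because the generic point of $\{s=0\}$ lies in $W$. By Nakayama's lemma $M$ is generated by $n$ elements. As $M$ has rank $n$ over the domain $B$, they form a basis $\e$.

Finally, $Y$ is affine over $X$, so \eqref{eqn:hartogs} gives $\tau(\e)\in Y(W)=Y(B)$. Reducing modulo $s$, we obtain a basis $\bar\e$ of $\E_F$ with $\tau(\bar\e)\in Y(R)$.
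\end{proof}

\subsection{Purity}\label{subsec:purity}

\begin{theorem}\label{thm:purity}
Let $X$ be a smooth variety over a field $k$, and let $Y$ be an affine $X$-scheme of finite type with an action of $\GL_n$.
\begin{enumerate}[(i)]
\item If $X\setminus U$ has codimension at least $2$, then every $Y$-bundle over $U$ extends to a blow-up $X'$ of $X$ centered outside $U$. If $\operatorname{char}k=0$, one can take $X'$ smooth.
\item A $Y$-bundle over $K$ that extends over $\OO_{X,x}$ for every $x$ of codimension one extends over an open set $U$ as in (i).
\end{enumerate}
\end{theorem}
\begin{proof}
The first assertion combines Theorem \ref{thm:criterion} and Proposition \ref{prop:curve}. In characteristic $0$, principalization of the ideal that is blown up \cite{Hir} gives a smooth model dominating $X'$.

For (ii), spread the $Y$-bundle out to $(\E,\tau)$ over a dense open set $U_0$. Let $x_1,\dots,x_r$ be the points of codimension one outside $U_0$. For each $i$ there is a basis $\e_i$ of $\E_K$ such that $\tau(\e_i)$ extends over a neighborhood $U_i$ of $x_i$. The locus in $U_0$ where $\e_i$ fails to be a basis of $\E$ is a proper closed subset, and its closure does not contain $x_i$. Remove this closure from $U_i$, together with all components of $X\setminus U_0$ other than $\overline{\{x_i\}}$. Then $U_i\cap U_j\subset U_0$ for $i\neq j$, and $\e_i$ spans $\E$ over $U_i\cap U_0$. So the $Y$-bundles glue over $U=\bigcup_{i\geq0}U_i$.
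\end{proof}

Together with Lemma \ref{lem:torsors}, this gives the result announced in the introduction.

\begin{corollary}\label{cor:torsors}
Let $G$ be a reductive group scheme over $X$, or a smooth affine $k$-group with reductive identity component. Then Theorem \ref{thm:purity} holds with $G$-torsors in place of $Y$-bundles. In particular, Theorem \ref{thm:intro1} holds.
\end{corollary}

Reductivity cannot be dropped. Over a field of characteristic $0$, consider the $\mathbb G_a$-torsor $\mathrm{SL}_2\to\A^2\setminus0$. It is nontrivial, since its total space is affine and its base is not. Every blow-up of $\A^2$ centered at the origin is dominated by a sequence of point blow-ups, on which $H^1(\OO)=0$. So the torsor extends to no such blow-up, although it extends over every valuation ring.

\section{Unramified forms and characteristic classes}

\subsection{The unramified Witt ring}
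Assume that $\operatorname{char}k\neq2$. Let $W_\nr(X)\subset W(K)$ be the ring of classes that come from $W(\OO_{X,x})$ for all $x$ of codimension one. These are the classes whose second residues vanish \cite[Chapter IV]{MH}. By the purity theorem of Manuel Ojanguren and Ivan Panin \cite{OP}, this is also the ring of global sections of the Witt sheaf, which is the definition used in \cite{BL}.

\begin{corollary}\label{cor:witt}
Let $q$ be a nondegenerate quadratic form over $K$ whose class lies in $W_\nr(X)$. Then $q$ is the generic fiber of a nondegenerate symmetric bilinear bundle over a blow-up of $X$, which can be taken smooth in characteristic $0$. Moreover
\[
\varinjlim W(X')\longrightarrow W_\nr(X)
\]
is an isomorphism, where $X'$ runs through the blow-ups of $X$ along nonzero ideals.
\end{corollary}
\begin{proof}
Let $x$ have codimension one, and let $q_x$ be a nondegenerate form over $\OO_{X,x}$ with the same Witt class as $q$. A primitive isotropic vector splits off a hyperbolic plane over $\OO_{X,x}$. So we may assume that $q_x$ is anisotropic over $K$. Then $q$ is the sum of $q_x\otimes K$ and a hyperbolic form. Hence the $\mathrm O_n$-torsor of $q$ is unramified, and Corollary \ref{cor:torsors} gives the first assertion.

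A blow-up of $X$ is an isomorphism over the points of codimension one. So the displayed map is well defined, and we have just shown that it is surjective. For injectivity, let $\E$ be a nondegenerate symmetric bilinear bundle over $X'$ whose generic fiber has a Lagrangian subspace $\Lambda$. Flatten the image of $\E$ in $\E_K/\Lambda$. On the resulting blow-up, $\Lambda\cap\E$ is a totally isotropic subbundle of half the rank. So $\E$ becomes metabolic.
\end{proof}

\subsection{Extension of characteristic classes}

\begin{corollary}\label{cor:classes}
Suppose that $\operatorname{char}k=0$. Let $G$ be an affine $k$-group with reductive identity component, and let $c\in H^i_\et(BG,\mu_m^{\otimes j})$. If $E$ is a $G$-torsor over $U$ and $X\setminus U$ has codimension at least $2$, then $c(E)$ lies in the image of
\[
H^i_\et(X,\mu_m^{\otimes j})\to H^i_\et(U,\mu_m^{\otimes j}).
\]
\end{corollary}
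\begin{proof}
Extend $E$ to a torsor $E'$ over a smooth blow-up $p:X'\to X$ centered outside $U$. The Gysin map $p_*$ commutes with restriction to $U$, over which $p$ is an isomorphism. So $p_*c(E')$ restricts to $c(E)$.
\end{proof}

\section{Congruences between signatures}\label{sec:signatures}
In this section $k=\R$. For $d\geq2$ and distinct positive real numbers $a_0=1,a_1,\dots,a_d$, let $X_a\subset\PP^{d+2}_\R$ be the variety
\begin{equation}\label{eqn:twoquadrics}
u^2=\sum_{i=0}^dx_i^2,\qquad v^2=\sum_{i=0}^da_ix_i^2 .
\end{equation}
It is smooth, because the pencil it defines has $d+3$ distinct singular members. At a real point $u$ and $v$ are nonzero. Setting $u=1$, we see that $X_a(\R)$ consists of two $d$-spheres, distinguished by the sign of $v/u$. By the topological classification \cite{Kr}, every smooth intersection of two real quadrics of dimension $d\geq 2$ with disconnected real locus has this form. We do not use this fact. Our goal is Theorem \ref{thm:intro3}, in the following more explicit form.

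\begin{theorem}\label{thm:signatures}
Let $d\geq2$ and $e=\lceil\log_2d\rceil+1$.
\begin{enumerate}[(i)]
\item If $X$ is a smooth complete intersection of dimension $d$ in a real projective space and $\phi\in W_\nr(X)$, then $\sign\phi$ is constant modulo $2^e$ on $X(\R)$.
\item The image of $\sign:W_\nr(X_a)\to\Z^2$ is the set of pairs $(s_1,s_2)$ with $s_1\equiv s_2\pmod{2^e}$.
\end{enumerate}
\end{theorem}

\subsection{Stiefel--Whitney classes}
Let $X$ be any smooth real variety. A class $\phi\in W_\nr(X)$ is represented by a symmetric bilinear bundle over an open set $U$ whose complement has codimension at least $2$. Its signature is locally constant on $U(\R)$. Removing a subset of codimension at least $2$ does not disconnect any component of $X(\R)$, so the signature extends uniquely to a locally constant function $\sign\phi$ on $X(\R)$.

We have $H^*_\et(\R,\Z/2)=\Z/2[\omega]$, where $\omega$ is the class of $-1$. Restriction to real points therefore defines maps
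\[
\ev^i:H^i_\et(X,\Z/2)\to H^0(X(\R),\Z/2).
\]
Their images depend only on the space $X(\mathbb C)$ with its complex conjugation.

\begin{proposition}\label{prop:sw}
Let $X$ be a smooth real variety, $\phi\in W_\nr(X)$ and $n\geq1$. If $\sign\phi$ is divisible by $2^n$, then the reduction of $2^{-n}\sign\phi$ modulo $2$ lies in the image of $\ev^{2^{n-1}}$.
\end{proposition}
\begin{proof}
We may assume that $X(\R)\neq\emptyset$, so $\phi$ has even rank. Adding hyperbolic planes, we represent it by a bundle over $U$ whose rank $r$ is divisible by $2^{n+1}$. Let $w_i\in H^i_\et(U,\Z/2)$ be the Stiefel--Whitney classes of this bundle. They are pulled back from $B\mathrm O_r$, and the total class of a diagonal form $\langle b_1,\dots,b_r\rangle$ is $\prod(1+(b_j))$; see \cite[\S 1]{EKV}.

At $x\in U(\R)$ the form has $\nu=(r-\sign\phi(x))/2$ negative squares, so $w_i$ evaluates to $\binom{\nu}{i}$. The integer $\nu$ is divisible by $2^{n-1}$. For $i=2^{n-1}$, Lucas's theorem gives
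\[
\binom{\nu}{2^{n-1}}\equiv\frac{\nu}{2^{n-1}}\equiv\frac{\sign\phi(x)}{2^n}\pmod 2.
\]
By Corollary \ref{cor:classes}, the class $w_{2^{n-1}}$ extends to $X$. Since $U(\R)$ is dense in $X(\R)$, the extension has the required values everywhere.
\end{proof}

\subsection{Proof of Theorem \ref{thm:signatures}}
(i) Assume that $X(\R)\neq\emptyset$. Subtracting a multiple of $\langle1\rangle$, we may suppose that $\sign\phi$ vanishes on one component. Then $\phi$ has even rank. If $\sign\phi\neq0$, let $2^n$ be the largest power of $2$ that divides it, so that $n\geq1$. The function $2^{-n}\sign\phi$ is not constant modulo $2$, and by Proposition \ref{prop:sw} it lies in the image of $\ev^{2^{n-1}}$.

For $i<d$, the weak Lefschetz theorem shows that $H^i_\et(X,\Z/2)$ comes from the ambient projective space, whose real locus is connected. So the image of $\ev^i$ consists of constant functions \cite[Proposition 2.4]{BL}. Hence $2^{n-1}\geq d$, that is, $n\geq e$.

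(ii) The class $\langle1\rangle$ has signature $(1,1)$. In view of (i), it is enough to find an unramified class with signature $(0,2^e)$. Put
\[
f=\frac{u-x_0}{v-x_0},\qquad\phi=2^{e-1}\langle1,-f\rangle .
\]
At a real point we have $|u|\geq|x_0|$ and $|v|\geq|x_0|$. So $f$ has the sign of $v/u$ wherever it is defined and nonzero, and the signatures of $\phi$ on the two spheres are $0$ and $2^e$.

The second residue of $\phi$ can be nonzero only along a prime divisor $P$ contained in $\{u=x_0\}$ or in $\{v=x_0\}$. There it is zero or similar to $2^{e-1}\langle1\rangle$. On $P$ one of the equations
\[
\sum_{i=1}^dx_i^2=0,\qquad\sum_{i=1}^da_ix_i^2=0
\]
holds. The coordinates $x_1,\dots,x_d$ do not all vanish on $P$, because their common zeros on $X_a$ are finite in number and $d\geq2$. Thus $d\langle1\rangle$ is isotropic over $\R(P)$. Since $d\leq2^{e-1}$, the Pfister form $2^{e-1}\langle1\rangle$ is isotropic over $\R(P)$, and therefore hyperbolic. All residues of $\phi$ vanish, so $\phi\in W_\nr(X_a)$. \qed

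\begin{corollary}
Let $X$ be a smooth real complete intersection of dimension $d\geq2$ with $X(\R)$ disconnected. Then the exponent of $C_X$ is at least $2d$. If $X$ is a cubic hypersurface of dimension $5$, the exponent is exactly $16$.
\end{corollary}
\begin{proof}
By Theorem \ref{thm:signatures} (i), the difference of the values on two components induces a surjection $C_X\to\Z/2^e$. For $d=5$ we have $e=4$, and for a cubic fivefold $C_X$ is killed by $16$ \cite[Theorem 1.7]{BL}.
\end{proof}

\end{document}
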